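# Every irreducible boundary mechanism acts as a reservoir for the symmetric exclusion process

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the one-dimensional symmetric simple exclusion process with arbitrary irreducible dynamics in a finite window at each boundary, running at the same speed as the bulk. No reversibility, monotonicity or smallness is assumed. On the half-line the process has a unique invariant measure, which it approaches from every initial state at rate $t^{-1/2+o(1)}$. We deduce that each boundary acts macroscopically as an equilibrium reservoir: the hydrodynamic limit, the dynamical and stationary Gaussian fluctuations, and the Derrida–Lebowitz–Speer large deviation functional are all universal. We also remove the subcriticality assumption of Erignoux, Gonçalves and Nahum for slow boundaries.

## 1. Introduction

### 1.1 The model

Fix $K\ge1$, and let $W=\{1-K,\dots,0\}$ and $\mathbb N=\{1,2,\dots\}$. A *boundary mechanism* is any family of rates $\mathsf r(\xi,\xi')\ge0$, for $\xi\ne\xi'\in\{0,1\}^W$. The *half-line process* on $\{0,1\}^{W\cup\mathbb N}$ has semigroup $P_t$ and generator
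$$\mathcal Lf(\eta)=\sum_{x\ge1-K}\big[f(\eta^{x,x+1})-f(\eta)\big]+\sum_{\xi'}\mathsf r(\eta_W,\xi')\big[f(\xi',\eta_{\mathbb N})-f(\eta)\big],$$
where $\eta^{x,x+1}$ is $\eta$ with the values at $x$ and $x+1$ exchanged.

The mechanism is *irreducible* if the finite chain on $\{0,1\}^W$ that uses the rates $\mathsf r$ and the exchanges inside $W$ is irreducible. This holds, for example, whenever some site flips at a positive rate in every configuration.

The *finite system* has bulk $\{1,\dots,N-1\}$, one mechanism on $W$, and the mirror image of a second mechanism on $\{N,\dots,N+K-1\}$. Every bond exchanges at rate one. Its stationary law is $\mu_N$.

### 1.2 Previous results

For mechanisms reversible with respect to a Bernoulli measure, one knows hydrostatics and hydrodynamics [ELS], fluctuations [S, LMO] and large deviations [DLS, BDGJL, BG].

Following a question of Spohn, Erignoux, Landim and Xu [ELX] asked what survives without detailed balance at the boundary. The matrix ansatz and the usual entropy production bound are then unavailable. They proved the stationary law of large numbers in three cases:

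- the generator does not increase degrees one and two;
- the rates depend weakly on the configuration;
- the boundary is infinitely faster than the bulk.

Erignoux [E] proved the hydrodynamic limit in the first two cases and stated the case of strong dependence as open.

More is known when the boundary rates are multiplied by $N^{-\theta}$. For $\theta=1$ one has hydrodynamics [DPTV, EGN1], dynamical large deviations [LMS] and, for one model, fluctuations from product initial states [BGT]. For $0<\theta<1$, Erignoux, Gonçalves and Nahum [EGN2] proved hydrodynamics for a two-site mechanism, under a hypothesis (H1) that makes a dual branching process subcritical. They asked whether (H1) can be dropped, and raised the question of fluctuations for non-reversible boundaries.

### 1.3 New results

**Theorem 1.** For every irreducible mechanism, the half-line process has a unique invariant measure $\mu$. For every local function $f$ and every $\beta<1/2$,
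$$\sup_\eta|P_tf(\eta)-\mu(f)|\le C_{f,\beta}\,(1+t)^{-\beta}.$$

No exponent $\beta>1/2$ is possible (Remark 6.2). Some non-degeneracy is needed, since a voter rule makes both constant configurations absorbing. We call $\alpha=\mu(\eta(0))\in(0,1)$ the *effective density* of the mechanism.

Consider now the finite system with irreducible mechanisms of effective densities $\alpha,\alpha'$. Put $\bar\rho(u)=\alpha+(\alpha'-\alpha)u$, $\chi(\rho)=\rho(1-\rho)$ and $\langle G,\eta\rangle=\sum_{x=1}^{N-1}G(x/N)\eta(x)$. Let $e^{t\Delta}$ be the Dirichlet heat semigroup on $[0,1]$. A *test function* is a Lipschitz function vanishing at $0$ and $1$. In (a) and (b) below, assume that $N^{-1}\langle G,\eta_0\rangle\to\int G\rho_0$ in probability for all continuous $G$, where $\rho_0$ is a measurable profile.

**Theorem 2.**

(a) *Hydrodynamics.* For $t>0$ and continuous $G$, $N^{-1}\langle G,\eta_{tN^2}\rangle\to\int G\rho_t$ in probability. Here $\partial_t\rho=\partial_u^2\rho$, $\rho_t(0)=\alpha$ and $\rho_t(1)=\alpha'$.

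(b) *Fluctuations.* Let $\rho^N$ solve the discrete heat equation with initial datum $\eta_0$ and boundary values $\alpha,\alpha'$ at $0,N$. The field $N^{-1/2}\langle G,\eta_{tN^2}-\rho^N_{tN^2}\rangle$, indexed by times and test functions, converges in finite-dimensional distributions to the centred Gaussian field with covariance
$$2\int_0^{s\wedge t}\!\!\int_0^1\chi(\rho_r)\,(e^{(t-r)\Delta}G)'\,(e^{(s-r)\Delta}H)'\,du\,dr .$$

(c) *Stationary state.* For every $\beta<1/2$, $\max_{0\le x\le N}|\mu_N(\eta(x))-\bar\rho(x/N)|\le C_\beta N^{-2\beta}$. Under $\mu_N$, for each test function $G$, the variable $N^{-1/2}\langle G,\eta-\bar\rho\rangle$ converges to a centred Gaussian with variance
$$\int_0^1\chi(\bar\rho)G^2-(\alpha-\alpha')^2\int_0^1G\,(-\Delta)^{-1}G .$$

(d) *Large deviations.* Let $\zeta$ be another such system with the same effective densities and the same initial bulk configuration. There is a coupling such that, for all $\delta,T>0$,
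$$\lim_{N\to\infty}\frac1N\log P\Big(\sup_{t\le TN^2}\sum_{x=1}^{N-1}|\eta_t(x)-\zeta_t(x)|>\delta N\Big)=-\infty .$$
Under $\mu_N$, the empirical density satisfies a large deviation principle in the weak topology, with speed $N$ and rate function
$$\mathcal S(\rho)=\sup_{F}\int_0^1\Big[\rho\log\frac\rho F+(1-\rho)\log\frac{1-\rho}{1-F}+\log\frac{F'}{\alpha'-\alpha}\Big]du .$$
The supremum is over $F\in C^1$ with $F(0)=\alpha$, $F(1)=\alpha'$ and $F'/(\alpha'-\alpha)>0$. If $\alpha=\alpha'$, take $F\equiv\alpha$ and omit the last term.

For slow boundaries, let $\nu_\rho$ be the Bernoulli product measure and $|\xi|$ the number of particles in $\xi$. Define the mean creation rate
$$\mathcal J(\rho)=\sum_{\xi,\xi'}\nu_\rho(\xi)\,\mathsf r(\xi,\xi')\,(|\xi'|-|\xi|).$$

**Theorem 3.** Multiply two irreducible mechanisms by $N^{-\theta}$, with $0<\theta<1$. Suppose each mean creation rate has a single zero in $[0,1]$, and call these zeros $\alpha,\alpha'$. Then Theorem 2(a) holds, and under $\mu_N$ the empirical density converges to $\bar\rho$.

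In [EGN2], $\mathcal J(\rho)=r(\rho_*-\rho)+b\rho(1-\rho)$, where $\rho_*$ is the reservoir density. For $r>0$ and $0<\rho_*<1$ this has a single zero for every $b\ge0$. So hypothesis (H1), which is $b<r$, is unnecessary.

### 1.4 Method

Changing the initial value at site $x$ creates a discrepancy that eventually reaches the window. We show that its arrival time stays spread over an interval of length of order $x^2$, even given the whole trajectory. The boundary noise then hides it at cost $C/x$ (Sections 3 and 4). This is an analogue of the asymptotic strong Feller property [HM].

The bound is critical: each dyadic scale contributes a constant, which may be large. We use it in two ways. First, systems with the same density at all scales can be recoupled (Section 5). That renewal argument follows ideas from the theory of $g$-measures [Be, JOP], where the corresponding critical case is known only for a small constant [BCJO]. Second, changing boundedly many scales preserves events of high probability (Proposition 4.4). Together these show that any ergodic phase invades every initial state, so there is only one phase.

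## 2. Linear estimates

Constants $C,c>0$ depend only on the mechanisms unless stated otherwise. All estimates are uniform in the initial configuration. We write $\|\cdot\|_p$ for norms of random variables and $|\cdot|_p$ for norms of sequences. Also $\nabla\phi(z)=\phi(z+1)-\phi(z)$ and $\ell_t=\sqrt{1+t}$. Sections 2–6 concern the half-line, and there $\langle\cdot,\cdot\rangle$ is the sum over $\mathbb N$.

Construct the process from Poisson clocks: one clock $\mathcal N_z$ for each bond $(z,z+1)$, and one for each boundary transition. Let $\mathcal F_t$ be their filtration. The chain restricted to $W\cup[1,m]$ is irreducible for every $m\ge0$. This gives:

**(FE)** With probability at least $c_m>0$, the bond $(m,m+1)$ is silent during $[0,1]$ and $\eta_1$ equals any prescribed pattern on $W\cup[1,m]$.

Let $p_t(x,y)$ be the kernel of the walk that jumps at rate one to each neighbour and is killed at $0$. The reflection principle and the standard bounds on the free kernel and its first two differences give
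$$p_t(x,y)\le\frac C{\ell_t}\Big(1\wedge\frac x{\ell_t}\Big)\Big(1\wedge\frac y{\ell_t}\Big)e^{-c|x-y|/\ell_t},\qquad|\nabla_xp_t(x,y)|\le\frac C{\ell_t^2}\Big(1\wedge\frac y{\ell_t}\Big)e^{-c|x-y|/\ell_t}.\tag{2.1}$$
Summing the first bound, for $\ell_t/2\le R\le\infty$,
$$\sum_{y\le R}\frac{p_t(x,y)}y\le C\min\Big(\frac1x,\frac x{\ell_t^2}\Big)e^{-cx/R}.\tag{2.2}$$
Note that $u\mapsto p_u(x,1)$ is the density of the hitting time of $0$ from $x$.

For summable $\phi$, put $\phi_u=p_u\phi$ and $\phi_u(0)=0$. Dynkin's formula gives, for any constant $a$,
$$\langle\phi,\eta_t-a\rangle=\langle\phi_t,\eta_0-a\rangle+\int_0^t\phi_u(1)\,(\eta_{t-u}(0)-a)\,du+M.\tag{2.3}$$
Here $M=-\sum_{z\ge0}\int_0^t\nabla\phi_{t-s}(z)\nabla\eta_{s-}(z)\,d\widetilde{\mathcal N}_z(s)$, and the tilde denotes compensation. The bracket of $M$ is at most $\int_0^t|\nabla\phi_u|_2^2du=\frac12(|\phi|_2^2-|\phi_t|_2^2)$. If $0\le\phi\le1$, its jumps are at most $1$, so Bernstein's martingale inequality applies.

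Fix an extremal invariant measure $\mu$, which exists by compactness. Set
$$\alpha=\mu(\eta(0)),\qquad S_x(\eta)=\sum_{y=1}^x\eta(y),\qquad g_n=|S_n/n-\alpha| .$$
By (FE), $0<\alpha<1$. The function $h_x(u)=\sum_{y\le x}p_u(y,1)$ has integral $x$. It has the decreasing majorant $\bar h_x(u)=C\min(\ell_u^{-1},x^2\ell_u^{-3})$, whose integral is at most $Cx$.

**Lemma 2.1.**

(a) There is $C_0$ such that $P(|S_x(\eta_t)-S_x(\eta_0)|>y)\le2e^{-cy}$ for all $x$ and all $y\ge C_0\ell_t$.

(b) If $R\ge4$, $t\ge R^2/2$ and $I\subset[1,4R]$ is an interval, then $P(\eta_t\text{ is constant on }I)\le Ce^{-c|I|}$.

(c) For all $n,x\ge1$ and $t>0$,
$$|S_x(\eta_t)-\alpha x-\iota|\le n+\int_0^th_x(u)g_n(\eta_{t-u})\,du+|\bar M| .$$
Here $\iota$ is a function of $\eta_0$ with $|\iota|\le Cx^2/\sqrt t$. Moreover $E\bar M^2\le x$, and $P(|\bar M|>ax)\le2ne^{-ca^2x}$ for $0<a\le1$.

(d) There are numbers $e_y\to0$ such that $\|\sum_{y\in I}(\eta(y)-\alpha)\|_{L^2(\mu)}\le\sqrt{|I|}+\sum_{y\in I}e_y$ for all finite $I\subset\mathbb N$. In particular $\mu(g_n)\to0$.

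*Proof.* (a) Take $\phi=1_{[1,x]}$ and $a=0$ in (2.3). The quantities $|\phi_t-\phi|_1$, $\int_0^t\phi_u(1)du$ and the bracket are all at most $C\ell_t$.

(b) Take $\phi=1_I$ and $h(u)=\phi_u(1)\le1$. Then $\int_0^{t-1}h\ge c|I|$ and $\int h^2\le|I|$. By (FE), $E[\eta_s(0)|\mathcal F_{s-1}]\ge c$. Consider
$$\int_1^th(t-s)\big(\eta_s(0)-E[\eta_s(0)|\mathcal F_{s-1}]\big)ds .$$
This is an average, over $s$ modulo $1$, of sums of martingale differences. By Azuma's and Minkowski's inequalities its $L^p$ norm is at most $C\sqrt{p|I|}$ for all $p\ge2$. So (2.3) shows that $I$ contains a particle except with probability $Ce^{-c|I|}$. The same holds for holes.

(c) Apply (2.3) to the interval $[j+1,j+x]$, with site $j$ in the role of site $0$, and average over $1\le j\le n$. The particle number in each such interval differs from $S_x$ by at most $n$.

(d) Let $t\to\infty$ in (2.3) for the stationary process. This gives the bound with $e_y=\|\int_0^\infty p_u(y,1)(\eta_{-u}(0)-\alpha)du\|_2$. The density $p_\cdot(y,1)$ is the $y$-fold convolution of $p_\cdot(1,1)$, so its Fourier transform tends to $0$ at every nonzero frequency. By ergodicity, the spectral measure of $\eta_s(0)-\alpha$ has no atom at $0$. Hence $e_y\to0$. ∎

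## 3. The position of a discrepancy given the trajectory

Attach an independent auxiliary clock to each bond $(z,z+1)$, $z\ge0$. The *spliced clock* of this bond uses $\mathcal N_z$ while $\eta(z)\ne\eta(z+1)$, and uses the auxiliary clock otherwise. The spliced clocks are again independent rate-one Poisson processes, and they also drive $\eta$.

A *label* follows the exchanges of the spliced clocks and is killed on reaching $0$. While it is alive it always sits on the same value of $\eta$, which we call its *colour*.

Given the original clocks, a label is a time-inhomogeneous Markov chain. Let $k_{s,t}(x,y)$ be its kernel, and $k_t=k_{0,t}$. This kernel is doubly substochastic, so it contracts $\ell^2$. It depends only on $\eta_s$ and the original clocks in $(s,t]$. Moreover $k_t=k_sk_{s,t}$ and $Ek_t=p_t$.

Let $v_t=v_0k_t$, with $0\le v_0\le1$ and $v_t(0)=0$. The values of $v$ are exchanged across bonds where $\eta$ differs, and follow the heat flow across the other bonds. Therefore
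$$\langle\phi,v_t\rangle=\langle\phi_t,v_0\rangle-\sum_{z\ge0}\int_0^t\nabla\phi_{t-s}(z)\,\nabla v_{s-}(z)\,1_{\{\nabla\eta_{s-}(z)\ne0\}}\,d\widetilde{\mathcal N}_z(s).\tag{3.1}$$

**Proposition 3.1.** $\|k_t(x,1)\|_4\le C\ell_t^{-2}e^{-cx/\ell_t}$ for all $x\ge1$ and $t\ge0$.

We first prove a crude smoothing estimate and then iterate it over scales.

**Lemma 3.2.** $E\sum_{z\le R}k_{R^2}(x,z)^2\le CR^{-1/16}$ for all $x$ and $R\ge1$.

*Proof.* We may take $R$ large. Put $t=R^2$, $t_0=t-R$, $w=R^{1/4}$ and $b=\lceil R^{1/16}\rceil$. Let $X$ be the label started at $x$. Let $X'$ equal $X$ until $t_0$ and use independent auxiliary clocks afterwards. By Jensen's inequality,
$$\sum_{z\le R}k_t(x,z)^2\le\sum_yk_{t_0}(x,y)\sum_{z\le R}k_{t_0,t}(y,z)^2 .$$
The terms with $y>2R$ have total expectation at most $Ce^{-c\sqrt R}$. By $\ell^2$ contraction, for every $s\in[t_0,t]$ the other terms have total expectation at most
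$$\pi(s)=P(X_{t_0}\le2R,\ X_s=X'_s,\text{ both alive}).$$

Stop the pair when one label is killed. Call a jump of $|X-X'|$ from $0$ to $1$ a *split*. The labels have the same colour, so while they are apart they move as independent walks. Thus $|X-X'|$ minus the number of splits is a martingale. The expected number of splits in $[t_0,t]$ is therefore at most $C\sqrt R$.

Work on the event defining $\pi(s)$. By Lemma 2.1(b), outside probability $Ce^{-R^c}$ there is a site of the colour of $X_s$ in $(X_s,X_s+b]$. Follow that site along the spliced clocks of $X$. Outside probability $Cb/\sqrt w$, within time $w$ either it becomes adjacent to $X$ or $X$ is killed. If it becomes adjacent before any split after time $s$, then a split occurs in the next unit of time with probability at least $c$. Hence
$$\pi(s)\le CR^{-1/16}+P(X\text{ is killed in }[s,s+w])+C\,E\#\{\text{splits in }[s,s+w+1]\}.$$
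Average over $s\in[t_0,t-w-1]$. The last two terms contribute at most $Cw/R+Cw/\sqrt R$. ∎

*Proof of Proposition 3.1.* By (2.1), $\|k_t(x,1)\|_1\le C\ell_t^{-2}e^{-cx/\ell_t}$. By Hölder's inequality it suffices to show $\|k_t(x,1)\|_8\le C/t$ for large $t$.

Put $v_s=k_s(x,\cdot)$. Below, $r$ and $R$ are powers of $2$, and $R_*$ is the largest such power not exceeding $\sqrt t/4$. Define
$$m(r)=\sup_{(t-r^2)_+\le s\le t}\Big\|\sum_{y\le r}v_s(y)\Big\|_8,\qquad\bar m(r)=\sup_{R\ge r}\frac{m(R)}{R^2}.$$
Since $m\le1$, we have $\bar m(R_*)\le C/t$.

The variable $\sum_{z\le R}k_{R^2}(y,z)^2$ is at most $1$. Its mean is at most $C\min(R^{-1/16},e^{-cy/R})$. So its square root has $L^8$ norm at most $CR^{-2a}e^{-cy/R}$, for some $a>0$. Now condition at time $s-R^2$ and use Minkowski's inequality. For $R\le R_*$ and $s\in[t-2R^2,t]$,
$$\Big\|\Big(\sum_{z\le R}v_s(z)^2\Big)^{1/2}\Big\|_8\le CR^{-2a}\sum_{j\ge1}e^{-c2^j}m(2^jR)\le CR^{2-2a}\bar m(2R).\tag{3.2}$$

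Let $r\le R_*/2$ and $s\in[t-r^2,t]$. Apply (3.1) at time $s$ with $\phi=1_{[1,r]}$. The first term is at most $Cr^2/t$. For the second term we use the Burkholder–Rosenthal inequality in the form
$$\Big\|\sum_z\int A_z\,d\widetilde{\mathcal N}_z\Big\|_8\le C\big(\|B\|_{L^2(du)}+\|B\|_{L^8(du)}\big),\qquad B(u)=\big\||A(u)|_2\big\|_8 .$$

Let $u$ denote time counted backwards from $s$, and let $Q_R=\{(u,z):u\le R^2,\ z<R\}$. By (2.1), $|\nabla\phi_u(z)|\le C/\ell_u$ everywhere. For $R\ge2r$, we also have $|\nabla\phi_u(z)|\le Cr^2/R^3$ outside $Q_R$. Split the integral into three kinds of region.

- On $Q_{2r}$, (3.2) gives the bound $C\sqrt{\log(2r)}\,r^{2-2a}\bar m(4r)$.
- On $Q_R\setminus Q_{R/2}$, for $4r\le R\le R_*$, it gives $Cr^2R^{-2a}\bar m(2R)$.
- Outside $Q_{R_*}$, the bound $|v|_2\le1$ gives $Cr^2R_*^{-3}\sqrt t\le Cr^2/t$.

Therefore $\bar m(r)\le C/t+C\sum_{R>r}R^{-a}\bar m(R)$. Downward induction on $r$ gives $\bar m(1)\le\frac Ct\prod_R(1+CR^{-a})\le C/t$. ∎

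## 4. Dependence on the initial configuration

Let $\eta^x$ be $\eta$ flipped at $x$. Write $D_xf(\eta)=f(\eta^x)-f(\eta)$ and $\operatorname{osc}f=\sup f-\inf f$.

**Lemma 4.1.** If $\eta$ and $\eta'$ agree outside $V=W\cup\{1\}$, then $|P_1f(\eta')|\le C\,(P_1|f|^{4/3}(\eta))^{3/4}$.

*Proof.* By Jensen's inequality it suffices to prove this with a small fixed time $\delta$ in place of $1$.

Let $j\ge1$. Let $\mathsf w$ be an ordered list of $n$ clock rings inside $W\cup[1,j]$ that contains each of the bonds $(1,2),\dots,(j-1,j)$. We define two events. In both, the bond $(j,j+1)$ is silent during $[0,\delta]$.

- In $A_{j,\mathsf w}$, the list of rings inside $W\cup[1,j]$ during $[0,\delta]$ is $\mathsf w$.
- In $B_{j,\mathsf w}$, during $[0,\delta/2]$ the bonds $(1,2),\dots,(j-1,j)$ are silent and the clocks inside $V$ turn $\eta_V$ into $\eta'_V$. The list during $(\delta/2,\delta]$ is $\mathsf w$.

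The events $A_{j,\mathsf w}$ partition the probability space, and the events $B_{j,\mathsf w}$ are disjoint. Irreducibility and the Poisson formula give $P(A_{j,\mathsf w})\le C_\delta2^nP(B_{j,\mathsf w})$. The law at time $\delta$ from $\eta'$ given $A_{j,\mathsf w}$ equals the law from $\eta$ given $B_{j,\mathsf w}$.

Thus $P_\delta f(\eta')=E_\eta[f(\eta_\delta)Z]$, where $Z=\sum1_{B_{j,\mathsf w}}P(A_{j,\mathsf w})/P(B_{j,\mathsf w})$. For small $\delta$,
$$EZ^4\le C_\delta\sum_{j,\mathsf w}8^nP(A_{j,\mathsf w})\le C_\delta\sum_{j\ge1}(e^{7\delta}-e^{-\delta})^{j-1}<\infty .$$
Hölder's inequality finishes the proof. ∎

For bounded $f$ and $t\ge0$, put $M_s=P_{t-s}f(\eta_s)$. Define
$$\sigma_s=E\big[|M_{s+1}-M_s|^{4/3}\,\big|\,\mathcal F_s\big]^{3/4}\quad(s\le t-1),\qquad\sigma_s=\operatorname{osc}f\quad(s>t-1).$$
Orthogonality of martingale increments gives
$$E\int_a^b\sigma_s^2\,ds\le E(M_{b+1}-M_a)^2\qquad(b\le t-1).\tag{4.1}$$

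**Proposition 4.2.** For $x\ge1$,
$$|D_xP_tf(\eta)|\le C\,E_\eta\int_0^tk_s(x,1)\,\sigma_s\,ds+\sum_yp_t(x,y)\|D_yf\|_\infty .\tag{4.2}$$
Consequently,
$$\|D_xP_tf\|_\infty\le\frac Cxe^{-cx/\ell_t}\operatorname{osc}f+\sum_yp_t(x,y)\|D_yf\|_\infty .\tag{4.3}$$

*Proof.* Drive a second process, started from $\eta^x$, by the spliced clocks. The two processes differ exactly at the label $X$ started at $x$, until $X$ is killed. Stop both martingales at that time or at $t$, whichever comes first. Survival to time $t$ gives the last term of (4.2).

Killing occurs at rate $1_{\{X_s=1\}}$. Just after it, both configurations agree with $\eta_{s-}$ outside $V$. For $s\le t-1$, apply Lemma 4.1 to the function $P_{t-s-1}f-M_{s-}$. It shows that the two values of $P_{t-s}f$ differ by at most $C\sigma_{s-}$. For $s>t-1$ this is trivial. Since $P(X_s=1|\mathcal F_s)=k_s(x,1)$, we obtain (4.2).

For (4.3), use Cauchy–Schwarz, (4.1) and Proposition 3.1. ∎

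We also need cancellation between discrepancies of opposite signs. For a pair $\eta,\eta'$, put
$$\mathsf s_x=|S_x(\eta)-S_x(\eta')|,\qquad d_L(\eta,\eta')=1_{\{\eta_W\ne\eta'_W\}}+\sum_{x\le L}\frac{\mathsf s_x}{x^2}.$$

**Lemma 4.3.** Let $f$ be continuous and $t\ge2$. Suppose $\|D_xP_sf\|_\infty\le b(x)$ for all $s\in[t/2,t]$. If $\eta_W=\eta'_W$, then for every $m\ge1$,
$$|P_tf(\eta)-P_tf(\eta')|\le C\sum_{x<m}\mathsf s_x\Big(\frac1x+\frac1{\sqrt t}\Big)\max_{x/3\le y\le3x}b(y)+\mathsf s_mb(m)+\sum_{x>m}|\eta(x)-\eta'(x)|\,b(x).$$

*Proof.* One can turn $\eta$ into $\eta'$ on $[1,m]$ using $\mathsf s_x$ exchanges across each bond $(x,x+1)$, $x<m$, and $\mathsf s_m$ flips at $m$. Indeed, these are the corner flips that move the height function $S(\eta)$ up to $S(\eta)\vee S(\eta')$ and then down to $S(\eta')$. Afterwards, flip the differing sites beyond $m$.

It remains to bound the effect of one exchange. For $x<6$, use two flips. For $x\ge6$, the exchange creates two adjacent discrepancies of opposite signs. Use common clocks, except that a bond joining the two discrepancies uses independent clocks. They then move as independent walks and annihilate on meeting.

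Stop at annihilation, at time $t/2$, or when one of them leaves $(x/2,2x)$. The meeting time $T$ satisfies $P(T>u)\le C/\sqrt u$. By Doob's inequality, an exit before $T$ has probability at most $P(T>x^2)+Cx^{-2}E(T\wedge x^2)\le C/x$. So the pair survives until the stopping time with probability at most $C(1/x+1/\sqrt t)$. On that event, remove the two discrepancies by two flips. ∎

The next estimate says that a small expectation stays small after an arbitrary change at distances comparable to the diffusive scale.

**Proposition 4.4.** For all $A\ge1$ and $\varepsilon>0$ there is $B=B(A,\varepsilon)\ge1$ with the following property. Let $g$ be local with $0\le g\le1$, and let $L\ge L_1(A,\varepsilon,g)$. If $t\le AL^2$ and $\eta,\eta'$ agree on $W\cup[1,L]$, then
$$P_tg(\eta')\le\varepsilon+B\,P_tg(\eta).$$

*Proof.* Put $u=P_tg$, $v_s=\sum_{x>L}k_s(x,\cdot)\le1$, $q_s=v_s(1)$ and $Q=\int_0^tq_s^2ds$. Below, $o(1)$ refers to $L\to\infty$, uniformly in $\eta$ and $t\le AL^2$. Proposition 3.1 gives $\|q_s\|_4\le C/L$.

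*Step 1: $E(Q-CA)_+=o(1)$.* Put $w=L^{3/2}$ and $\phi(y)=Cw^{-1}e^{-cy/\sqrt w}$. For $s\ge w$, Proposition 3.1 gives $E[q_s^2|\mathcal F_{s-w}]\le Z_s^2$, where $Z_s=\langle\phi,v_{s-w}\rangle$.

Since $Ev_s(y)\le y/L$, we have $EZ_s\le C/L$. By (3.1), $\operatorname{Var}Z_s\le|\phi|_2^2\le CL^{-9/4}$. Hence $\int_w^tZ_s^2ds\le CA$, up to an error of mean $o(1)$.

The variables $q_s^2-E[q_s^2|\mathcal F_{s-w}]$ are orthogonal at time distance greater than $w$. So their integral has second moment at most $CtwL^{-4}=o(1)$. Finally, $E\int_0^wq_s^2ds=o(1)$.

*Step 2.* We claim that for fixed $\kappa\in(0,1)$ and large $L$,
$$\sum_{x>L}|D_xu|\le\lambda\,(u+\kappa)\quad\text{everywhere},\qquad\lambda=C\sqrt{A\log(2/\kappa)}.\tag{4.4}$$
By (4.2) and (2.1), the left side is at most $CE\int_0^{(t-1)_+}q_s\sigma_sds+o(1)$. With $\Delta_s=M_{s+1}-M_s$, we have $\sigma_s\le\sigma_s'+\sigma''_s$, where
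$$\sigma'_s=E[\Delta_s^21_{\{|\Delta_s|\le\kappa\}}|\mathcal F_s]^{1/2},\qquad\sigma''_s=\kappa^{-1/2}E[\Delta_s^2|\mathcal F_s]^{3/4}.$$
Since $E\int\Delta_s^2ds\le1$, Hölder's inequality gives $E\int q\sigma''\le\kappa^{-1/2}(E\int q^4)^{1/4}=o(1)$.

For $\sigma'$, use the convex function $\psi(m)=(m+\kappa)\log(1+m/\kappa)$. When $|\Delta|\le\kappa$, it satisfies $\psi(m+\Delta)-\psi(m)-\psi'(m)\Delta\ge\Delta^2/(4(m+\kappa))$. Therefore
$$E\int\frac{(\sigma_s')^2}{M_s+\kappa}\,ds\le4E\psi(M_t)\le4(u+\kappa)\log(2/\kappa).$$
By Step 1,
$$E\int q_s^2(M_s+\kappa)\,ds\le E[Q(M_t+\kappa)]\le CA(u+\kappa)+o(1).$$
Cauchy–Schwarz now gives (4.4). The $o(1)$ terms are absorbed because $\kappa$ is fixed.

*Step 3.* Start from $\xi_0=\eta$, and let each site independently adopt its value in $\eta'$ at rate one. By (4.4) and Gronwall's lemma, $Eu(\xi_r)\le e^{\lambda r}(u(\eta)+\kappa)$. By (4.3), $\sum_{x>L}\|D_xu\|_\infty\le C_A$ for large $L$. Hence
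$$u(\eta')\le e^{\lambda r}(u(\eta)+\kappa)+C_Ae^{-r}.$$
Choose $r$ with $C_Ae^{-r}\le\varepsilon/2$. Then choose $\kappa$ with $\kappa e^{\lambda r}\le\varepsilon/2$, which is possible because $\lambda=o(\log(1/\kappa))$. ∎

## 5. Recoupling two systems with the same density

Put $U_T=\frac1T\int_0^TP_sg_n\,ds$, suppressing $n$ in the notation.

Our couplings are built from consecutive pieces. The length of each piece is determined by the joint past. Given that past, each coordinate evolves during the piece with the law of the process. So each coordinate is a copy of the process, and the Markov property and optional stopping hold at the ends of pieces.

**Proposition 5.1.** For every small $\varepsilon>0$ there are $\gamma,\varepsilon_0\in(0,1)$ with the following property. For every $n$ and all $T\ge T_0(\varepsilon,n)$, there is an integer $L\in[\gamma\sqrt T,\sqrt T]$ such that the following holds. Whenever two initial laws satisfy $\nu(U_{2T}),\nu'(U_{2T})\le\varepsilon_0$, there are a coupling, independent up to time $T$, and a stopping time $\tau\in T+\mathbb Z_+$ with
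$$\tau\le T+2\varepsilon^2L^2\le5T/4,\qquad P\big(d_L(\eta_\tau,\eta'_\tau)\ge\varepsilon\big)\le\varepsilon .$$

It matters that $\gamma$ and $\varepsilon_0$ do not depend on $n$.

*Proof.* Put $\Lambda=\lceil\varepsilon^{-2}\rceil$, $L_j=\Lambda^{2j}L_0$ and $t_j=\Lambda^2L_j^2$. The integer $L_0$ is large, depending on $\varepsilon$ and $n$. Let $J$ be maximal with $L_J\le c_1\Lambda^{-3}\sqrt T$, where $c_1$ is a small constant. Set $L=L_J$ and $\gamma=c_1\Lambda^{-5}$.

*Step 1: one stage.* Suppose that a pair of configurations satisfies
$$d_{L_j}<\varepsilon,\qquad\mathsf s_x\le6x/\Lambda^2+4C_0L_j/\Lambda\quad\text{for }L_j<x\le\Lambda^3L_j.\tag{5.1}$$
We claim that it can be coupled for time $t_j$ so that $d_{L_{j+1}}<\varepsilon$ at the end with probability at least $3/4$.

Write $t=t_j$ and $R=L_{j+1}$. Let $f$ be $1$-Lipschitz for $1\wedge(d_R/\varepsilon)$. Then $\operatorname{osc}f\le1$ and $\|D_yf\|_\infty\le\frac2{\varepsilon y}1_{\{y\le R\}}$. By (4.3), (2.2) and Lemma 4.3 with $m\to\infty$,
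$$|P_tf(\eta)-P_tf(\eta')|\le C\sum_x\frac{\mathsf s_x}{x^2}\Big(1+\frac x{\sqrt t}\Big)\Big(1+\frac1\varepsilon\Big(1\wedge\frac{x^2}t\Big)\Big)e^{-cx/R}.$$
The range $x\le L_j$ contributes at most $C\varepsilon$. By (5.1), the range $L_j<x\le\Lambda^3L_j$ contributes at most $C/(\varepsilon\Lambda)$. Since $\mathsf s_x\le x$, the remaining range contributes at most $C\varepsilon^{-1}\Lambda e^{-c\Lambda}$. The total is at most $C\varepsilon\le1/4$.

Kantorovich–Rubinstein duality on the finite set $\{0,1\}^{W\cup[1,R]}$ gives the required coupling of the final patterns. Extend it to paths by sampling each path given its final pattern.

*Step 2: one attempt.* Call a configuration *flat* if $|S_x-\alpha x|\le x/\Lambda^2$ for all $L_0\le x\le\Lambda L$. An attempt starts from two flat configurations.

First run them independently for one unit of time. Abort unless, in both copies:

- the bond $(L_0,L_0+1)$ is silent;
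- the final configuration is empty on $W\cup[1,L_0]$;
- each bond $(x,x+1)$ with $x>L_0$ rings at most $x/\Lambda^2$ times.

By (FE) and independence, this has probability $p\ge p_0(L_0,\Lambda)>0$. Afterwards $d_{L_0}=0$, and $\mathsf s_x\le6x/\Lambda^2$ for $L_0<x\le\Lambda L$.

Then run the stages $j=0,\dots,J-1$. Abort if (5.1) fails at the start of stage $j$, or if $d_{L_{j+1}}\ge\varepsilon$ at its end. The attempt *succeeds* if it is never aborted.

Condition on a successful first unit of time. Let $\pi_j$ be the probability of passing the first $j$ stages. These stages last at most $2L_j^2/\Lambda^2$ in total. Apply Lemma 2.1(a) to each coordinate. The probability of passing them and then violating (5.1) is at most $4\Lambda^3L_je^{-cL_j/\Lambda}$, which is at most $2^{-j-2}$ when $L_0$ is large. Hence $\pi_{j+1}\ge\frac34(\pi_j-2^{-j-2})$. By induction, $\pi_{j+1}\ge\pi_j/2$ and $\pi_j\ge2^{-j}$.

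The expected duration of the attempt is therefore at most
$$1+p\sum_{j<J}\pi_jt_j\le1+4p\pi_Jt_{J-1}\le5t_{J-1}\,P(\text{success}).\tag{5.2}$$
The last inequality holds for large $T$, because then $p_02^{-J}t_{J-1}\ge1$.

*Step 3: repeated attempts.* Put $H=L^2/\Lambda=\Lambda t_{J-1}$. From time $T$ on, whenever no attempt is running, proceed as follows. If both configurations are flat, start an attempt. Otherwise run them independently for one unit of time. Let $\tau$ be the earlier of the first success and the first time $\ge T+H$ at which no attempt is running. Then $\tau\le T+2H$.

At most one attempt succeeds, so (5.2) bounds the expected total duration of all attempts by $5t_{J-1}$. Hence
$$P(\text{no success})\le\frac5\Lambda+\frac1H\sum_{0\le i<H}\big[P(\eta_{T+i}\text{ not flat})+P(\eta'_{T+i}\text{ not flat})\big].\tag{5.3}$$

For $i\in\mathbb Z$, let $G_i$ be the integral of $g_n(\eta_s)$ over $[T+i-1,T+i]\cap[0,2T]$. Let $G_i^*=\sup_{m\ge1}\frac1m\sum_{0\le k<m}G_{i-k}$. At time $T+i$, the integral in Lemma 2.1(c) is at most $CxG_i^*$, by the majorant $\bar h_x$. For $L_0\le x\le\Lambda L$, our choices of $L_0$ and $c_1$ make $n$ and $|\iota|$ at most $x/(4\Lambda^2)$.

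So if $\eta_{T+i}$ is not flat, then either $G_i^*>c\Lambda^{-2}$, or $|\bar M|>x/(4\Lambda^2)$ for some $x\ge L_0$. By the Hardy–Littlewood maximal inequality, the first case occurs for at most $C\Lambda^2\int_0^{2T}g_n(\eta_s)ds$ indices $i$. Since $T/H\le\Lambda/\gamma^2$, the right side of (5.3) is at most
$$5/\Lambda+C\Lambda^3\gamma^{-2}\varepsilon_0+4n\sum_{x\ge L_0}e^{-cx/\Lambda^4}.$$
This is at most $\varepsilon$ if $\varepsilon_0=\varepsilon_0(\varepsilon)$ is small and $L_0$ is large. ∎

## 6. Proof of Theorem 1

### 6.1 There is only one phase

**Proposition 6.1.** For every $\delta>0$ there is $n$ such that $\|U_T\|_\infty\le4\delta$ for all large $T$.

*Proof.* Fix a small constant $\varepsilon$, with $\gamma,\varepsilon_0$ from Proposition 5.1. We may assume $\delta\le\varepsilon_0$. Choose, in this order:

- $A=2+6/\delta^2$;
- $B=B\big((2A+1/\delta)/\gamma^2,\ \varepsilon\delta\big)$ from Proposition 4.4;
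- $n$ with $2B\mu(g_n)\le\varepsilon\delta$, using Lemma 2.1(d).

Let $\mathcal G_T$ be the closed set $\{U_{2T}\le\delta\}$.

*Claim.* For large $T$, the process started anywhere in $\mathcal G_T$ hits $\mathcal G_{AT}$ by time $3T/\delta$ with probability at least $1/2$.

To prove the claim, use Proposition 5.1 to couple this process $\eta$ with a copy $\eta'$ started from $\mu$. Put $f=1\wedge(U_{2AT}/\delta)$ and $t=T/\delta$.

Since $\|D_yg_n\|_\infty\le1/y$, the bounds (4.3) and (2.2) give $\|D_yf\|_\infty\le C/(\delta y)$. Applying them again gives $\|D_xP_sf\|_\infty\le C/x$ for $x\le3L$ and $s\in[t/2,t]$. This $C$ does not depend on $\varepsilon,\delta,A$ or $n$.

Suppose $d_L(\eta_\tau,\eta'_\tau)<\varepsilon$. Let $\xi$ equal $\eta'_\tau$ on $W\cup[1,L]$ and $\eta_\tau$ elsewhere. Since $x\mapsto\mathsf s_x$ is $1$-Lipschitz, $\mathsf s_L\le L\sqrt{2\varepsilon}$. Lemma 4.3 with $m=L$, followed by Proposition 4.4, gives
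$$P_tf(\eta_\tau)\le C\sqrt\varepsilon+\delta^{-1}P_tU_{2AT}(\xi)\le C\sqrt\varepsilon+\varepsilon+B\delta^{-1}P_tU_{2AT}(\eta'_\tau).$$
Because $\eta'$ is stationary and $T\le\tau\le2T$,
$$E\,P_tU_{2AT}(\eta'_\tau)\le\frac1{2AT}\int_{T+t}^{2T+t+2AT}Eg_n(\eta'_s)\,ds\le2\mu(g_n).$$
Thus $Ef(\eta_{\tau+t})\le C\sqrt\varepsilon+3\varepsilon\le1/2$. Since $f=1$ outside $\mathcal G_{AT}$, the claim follows.

Let $\mathcal H(T)$ be the supremum, over initial states, of the expected hitting time of $\mathcal G_T$. The function $U_{2T}$ is continuous and $\mu(U_{2T})<\delta$, so $\mathcal G_T$ contains a cylinder set. By (FE), $\mathcal H(T)<\infty$. The claim and the strong Markov property give, for large $T$,
$$\mathcal H(AT)\le2\big(\mathcal H(T)+3T/\delta\big).$$
Along a sequence $T=A^kT_0$, it follows that $\limsup\mathcal H(T)/T\le\frac{6/\delta}{A-2}=\delta$.

So for some $T$ we have $\|U_{2T}\|_\infty\le\mathcal H(T)/(2T)+\delta\le2\delta$. The Markov property then gives $\|U_{T'}\|_\infty\le4\delta$ for all $T'\ge2T$. ∎

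Thus, for each $\varepsilon$ and a suitable $n$, Proposition 5.1 applies to *all* initial laws once $T$ is large.

We record a second consequence. For two copies started from the same configuration,
$$\|S_x(\eta_T)-S_x(\eta'_T)\|_2=o(x)\quad\text{as }x\to\infty,\tag{6.1}$$
uniformly in $T$ and in the initial state. Indeed, the term $\iota$ in Lemma 2.1(c) cancels. The integral there is at most $x$. Cutting time into blocks of fixed length and using $\bar h_x$ and Proposition 6.1, we see that its mean is at most $C\delta x+C_\delta$, for every $\delta>0$.

### 6.2 The rate

Fix a local $f$ and $\beta\in(0,1/2)$. Constants may now depend on both. Put $u_t=P_tf$ and
$$w(r)=\sup_\eta\operatorname{Var}_\eta\big(u_r(\eta_{2r})\big)^{1/2},\qquad m(t)=1+\sup_{r\le t}r^\beta w(r),\qquad\Gamma(t)=t^{-\beta}m(t).$$
We show that $\operatorname{osc}u_t\le C\Gamma(t)$, and then that $m$ is bounded.

*Gradient.* Let $t$ be large and $r_i=2^{-i}t$. Split the integral in (4.2) into the blocks $t-s\in[r_i/2,r_i]$ with $r_i\ge6$, and a remainder of bounded length. By (4.1) and the Markov property, $E\int\sigma_s^2ds$ over block $i$ is at most $w(r_i/3)^2$. Proposition 3.1 gives
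$$\|D_xu_t\|_\infty\le Ce^{-cx/\sqrt t}\Big[\frac{w(t/3)}x+\frac1t\Big(1+\sum_{i\ge1}\sqrt{r_i}\,w(r_i/3)\Big)\Big]\le\frac{C\,\Gamma(t)}xe^{-c'x/\sqrt t}.$$
This is where $\beta<1/2$ is used. By Lemma 4.3, if $\eta_W=\eta'_W$, then
$$|u_t(\eta)-u_t(\eta')|\le C\,\Gamma(t)\sum_x\frac{\mathsf s_x}{x^2}e^{-cx/\sqrt t}.\tag{6.2}$$

*Oscillation.* Apply Proposition 5.1 to any two initial states, with a fixed small $\varepsilon\le1/4$ and $T=t/2$. Then $t-\tau\in[t/4,t/2]$. On the event $\{d_L<\varepsilon\}$ the sum in (6.2) is bounded, because $L\ge\gamma\sqrt T$. Optional stopping gives
$$\operatorname{osc}u_t\le\tfrac14\operatorname{osc}u_{t/4}+C\,\Gamma(t).$$
Since $4^\beta/4<1/2$ and $m$ is non-decreasing, iteration gives $\operatorname{osc}u_t\le C\,\Gamma(t)$.

*Variance.* Now let $\varepsilon$ be arbitrarily small. Apply Proposition 5.1 with $T=2r$ to two copies started from the same state. Then $3r-\tau\in[r/2,r]$.

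Let $\mathsf s_x$ refer to the pair at time $\tau$. Use Lemma 2.1(a) with a union bound over the possible values of $\tau$, together with (6.1). This gives $\|\mathsf s_x\|_2\le C\varepsilon L+o(x)$ for large $r$ and $x>L$. By independence up to time $T$, optional stopping and (6.2),
$$\begin{aligned}\operatorname{Var}\big(u_r(\eta_T)\big)^{1/2}&\le\|u_{3r-\tau}(\eta_\tau)-u_{3r-\tau}(\eta'_\tau)\|_2\\&\le\sqrt\varepsilon\operatorname{osc}u_{r/2}+C\,\Gamma(r)\Big[\varepsilon+\sum_{x>L}\frac{\|\mathsf s_x\|_2}{x^2}e^{-cx/\sqrt r}\Big].\end{aligned}$$
So $w(r)\le(C\sqrt\varepsilon+o(1))\Gamma(r)$ as $r\to\infty$, with $C$ independent of $\varepsilon$. Hence $r^\beta w(r)\le m(r)/2$ for all large $r$, and $m$ is bounded.

We have shown $\operatorname{osc}P_tf\le Ct^{-\beta}$. This gives both uniqueness and the stated rate. ∎

**Remark 6.2.** Suppose the bound of Theorem 1 held for $f=\eta(0)$ with some $\beta\in(1/2,1)$. Starting from the empty configuration, (2.3) would give
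$$E\eta_t(1)-\alpha=-\alpha\sum_yp_t(1,y)+O(t^{-\beta}).$$
The right side has exact order $t^{-1/2}$, so the bound would fail for $f=\eta(1)$.

## 7. Proof of Theorem 2(a)–(c)

### 7.1 The boundary term

Run the finite and half-line processes with the same clocks and initial values on $W\cup[1,N]$. The first disagreement in $W$ must arrive at a ring of $(0,1)$. Moreover, the content of site $1$ at that ring, traced backwards, must reach $N$ before $0$. By time $s$ this has probability at most $Cse^{-cN/\ell_s}$.

Use this for $s\le N^2/\log^4N$, and use the Markov property for larger $s$. Since the exponent in Theorem 1 is arbitrary, we get for every $\beta<1/2$
$$\sup_\eta|E_\eta\eta_s(0)-\alpha|\le C(1+s\wedge N^2)^{-\beta}.\tag{7.1}$$
The stationary mean profile is affine on $[0,N]$, so this proves the first statement of (c).

We claim that, for deterministic $\varphi$,
$$\Big\|\int_0^\infty\varphi(s)(\eta_s(0)-\alpha)\,ds\Big\|_2\le CN^{1-2\beta}\|\varphi\|_{L^2}+CN^{-2\beta}\|\varphi\|_{L^1}.\tag{7.2}$$
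Let $X^r_s=E[\eta_s(0)-\alpha|\mathcal F_{(s-r)_+}]$, for $r=0,1,2,4,\dots,r_*$ with $r_*\asymp N^2$. By (7.1), the contribution of $X^{r_*}$ obeys (7.2).

The difference between $X_s^r$ and its predecessor is bounded by $Cr^{-\beta}$. These differences are orthogonal at time distance greater than $r$. So they contribute at most $Cr^{1/2-\beta}\|\varphi\|_{L^2}$. Summing over $r$ proves (7.2). The same bound holds at the right boundary.

### 7.2 Laws of large numbers

For $G$ on the bulk, let $G_s$ be its evolution under the discrete heat equation with zero values at $0$ and $N$. As in (2.3),
$$\langle G,\eta_t-\rho^N_t\rangle=\int_0^t\big[G_{t-s}(1)(\eta_s(0)-\alpha)+G_{t-s}(N-1)(\eta_s(N)-\alpha')\big]ds+M,\tag{7.3}$$
where
$$M=-\sum_{z=0}^{N-1}\int_0^t\nabla G_{t-s}(z)\nabla\eta_{s-}(z)\,d\widetilde{\mathcal N}_z(s),\qquad EM^2\le\tfrac12|G|_2^2 .$$

Suppose $|G(x)|\le a\sin(\pi x/N)$, as holds for test functions. The maximum principle gives $|G_s(x)|\le ae^{-4s/N^2}\sin(\pi x/N)$. By (7.2), the boundary term in (7.3) has $L^2$ norm at most $CaN^{1-2\beta}$. Fix $\beta\in(1/4,1/2)$, so that this is $o(\sqrt N)$. In particular,
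$$\sup_t\|\langle G,\eta_t-\rho^N_t\rangle\|_2\le Ca\sqrt N,\qquad\|\langle G,\eta-\bar\rho\rangle\|_{L^2(\mu_N)}\le Ca\sqrt N.\tag{7.4}$$
The second bound follows from the first by letting $t\to\infty$.

Expansion in sine modes shows that $\rho^N_{tN^2}(\lfloor uN\rfloor)\to\rho_t(u)$ in probability, locally uniformly for $t>0$. Together with $L^1$ approximation of $G$, this proves (a) and the hydrostatic limit.

### 7.3 Fluctuations

To identify the bracket of $M$, we show that
$$N^{-3}\int\sum_z\Phi\Big(\frac t{N^2},\frac zN\Big)\Big[(\nabla\eta_t(z))^2-2\chi(\rho^N_t(z))\Big]dt\longrightarrow0\quad\text{in }L^1\tag{7.5}$$
for continuous $\Phi$ with compact support in $(0,\infty)\times(0,1)$. The integrands are bounded, so this extends to bounded piecewise continuous $\Phi$ with bounded support.

Take $G=1_{\{x\}}$ in (7.3), with $x/N$ bounded away from $0$ and $1$. The two boundary weights are $O(N^{-2})$ and have integral at most $1$. So the boundary term tends to $0$ in $L^2$, by (7.2). The part of $M$ before time $t-N$ has second moment at most $|G_N|_2^2\to0$.

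Thus, up to $o(1)$ in $L^2$, the variable $\eta_t(x)-\rho^N_t(x)$ equals the part of $M$ over $[t-N,t]$. The bracket of that part is
$$V(t,x)=\int_0^N\sum_z(\nabla G_s(z))^2(\nabla\eta_{t-s}(z))^2\,ds\in[0,\tfrac12].$$
For $\eta\in\{0,1\}$ we have $(\eta-\rho)^2=\chi(\rho)+(1-2\rho)(\eta-\rho)$. Taking conditional expectations gives
$$E[V(t,x)|\mathcal F_{t-N}]=\chi(\rho^N_t(x))+o(1)\quad\text{in }L^1 .$$

After averaging against $\Phi$ the conditioning can be dropped, because the differences are orthogonal at time distance greater than $N$. Up to errors $O(e^{-c\sqrt N})$, the weights $(\nabla G_s(z))^2$ depend only on $(s,z-x)$. They concentrate on $|z-x|\le N^{3/4}$, and their total mass tends to $1/2$. This proves (7.5).

For sine polynomials $G$, the martingales $N^{-1/2}M$ have jumps $O(N^{-3/2})$. By (7.5), their joint brackets converge to the covariance in (b). The martingale central limit theorem applies. The bound $EM^2\le\frac12|G|_2^2$ extends the convergence to all test functions. Since the boundary term is $o(\sqrt N)$, (b) follows.

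For (c), start from $\mu_N$ and write
$$\langle G,\eta_{tN^2}-\bar\rho\rangle=\langle G,\eta_{tN^2}-\rho^N_{tN^2}\rangle+\langle G_{tN^2},\eta_0-\bar\rho\rangle .$$
By (7.4), the last term has $L^2$ norm at most $Cae^{-4t}\sqrt N$. Apply (b), and then let $t\to\infty$. The limit is Gaussian with variance $2\int_0^\infty\!\int\chi(\bar\rho)\,((e^{s\Delta}G)')^2\,du\,ds$.

Finally, differentiate $\int\chi(\bar\rho)(e^{s\Delta}G)^2du$ in $s$ and use $\partial_u^2\chi(\bar\rho)=-2(\alpha-\alpha')^2$. This gives the stated formula. ∎

## 8. Proof of Theorem 2(d)

Use the basic coupling [L, Ch. VIII]. Bonds between bulk sites use common clocks, unless their ends carry discrepancies of opposite signs. All other clocks are independent. In the bulk, $\omega=|\eta-\zeta|$ then evolves by exclusion, and adjacent opposite discrepancies annihilate at rate $2$.

*Step 1: few discrepancies leave the boundary.* Consider any invariant law of the coupled half-line process. Its marginals are the two invariant measures given by Theorem 1. Let $m(x)=E\omega(x)$, and let $a(x)$ be the probability of opposite discrepancies at $x$ and $x+1$. Stationarity gives
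$$m(x+1)+m(x-1)-2m(x)=2a(x-1)+2a(x)\qquad(x\ge2).$$
Since $m$ is bounded, it is non-increasing and $a(x)\to0$.

Let $I=(x,x+b]$. If $I$ contains opposite discrepancies, then with probability at least $c_b$ it contains an adjacent opposite pair one time unit later. So the probability that $I$ contains opposite discrepancies tends to $0$ as $x\to\infty$. The two effective densities are equal, so Lemma 2.1(d) gives
$$b\,m(\infty)\le\limsup_{x\to\infty}E\Big|\sum_{y\in I}(\eta(y)-\zeta(y))\Big|\le2\sqrt b .$$
Hence $m(\infty)=0$.

Fix $\varepsilon>0$. The invariant laws form a compact set, so by Dini's theorem there is $j\ge2$ with $m(j)\le\varepsilon/3$ for all of them. Limits of time averages are invariant. So there is $T_1$ such that $E\int_0^{T_1}\omega_s(j)ds\le\varepsilon T_1/2$ from every initial pair. For large $N$, the finite system therefore satisfies
$$E\int_0^{T_1}\big(\omega_s(j)+\omega_s(N-j)\big)\,ds\le2\varepsilon T_1\tag{8.1}$$
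from every initial pair. Here $j$ and $T_1$ are chosen large enough for both ends.

*Step 2: an exponential bound.* Let $\phi_u(x)$ be the probability that the walk from $x$ stays in $(j,N-j)$ up to time $u$. Put $h(u)=\phi_u(j+1)$ and $\psi_s=1+\phi_{t-s}/\varepsilon$. Define $Z_s=\prod_x\psi_s(x)^{\omega_s(x)}$.

Annihilation decreases $Z$. Allowing the jumps forbidden by exclusion only increases its drift, since $\psi(x)/\psi(y)+\psi(y)/\psi(x)\ge2$. The interior terms then cancel against $\partial_s\psi_s$. So the drift of $Z_s$ is at most $\varepsilon^{-1}h(t-s)(\omega_s(j)+\omega_s(N-j))Z_s$. Since $Z_0=1$,
$$E\big[Z_te^{-Y/\varepsilon}\big]\le1,\qquad Y=\int_0^th(t-s)\big(\omega_s(j)+\omega_s(N-j)\big)\,ds .$$

The function $h$ is decreasing, with $h(u)\le C/\ell_u$ and $\int h\le N/2$. Hence $\int h^2\le C\log N$. Cut time into blocks of length $T_1$. By (8.1) and Azuma's inequality, $P(Y>2\varepsilon N)\le e^{-c_\varepsilon N^2/\log N}$. Therefore, uniformly in $t$,
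$$P\Big(\sum_{x=1}^{N-1}\omega_t(x)>\delta N+2j\Big)\le e^{2N}(1+1/\varepsilon)^{-\delta N}+e^{-c_\varepsilon N^2/\log N}.\tag{8.2}$$
Since $\varepsilon$ is arbitrary, a positive density of discrepancies is superexponentially unlikely.

For the supremum over $t\le TN^2$, take a union bound over a grid of mesh $1/N$. The probability of $\delta N$ rings in one grid interval is at most $e^{-c_\delta N\log N}$. This proves the first statement.

*Step 3: the stationary law.* Letting $t\to\infty$ along a subsequence gives a coupling of the two stationary laws that satisfies (8.2). So their empirical densities are exponentially equivalent.

Take $\zeta$ to have one-site reservoirs reversible for $\nu_\alpha$ and $\nu_{\alpha'}$. Their effective densities are $\alpha$ and $\alpha'$. For that model, the stationary empirical density satisfies the large deviation principle with speed $N$ and rate function $\mathcal S$; see [DLS], [BG] and [BDGJL, Cor. 2.4]. Exponential equivalence transfers it to $\mu_N$ [DZ, Thm. 4.2.13]. ∎

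## 9. Proof of Theorem 3

Write $\operatorname{logit}\rho=\log\frac\rho{1-\rho}$. Let $\lambda_x$ equal $\operatorname{logit}\alpha$ on the left window and $\operatorname{logit}\alpha'$ on the right window, and be affine in between. For a law $\pi$, put
$$\mathcal E(\pi)=\sum_\eta\pi(\eta)\Big[\log\pi(\eta)-\sum_x\lambda_x\eta(x)\Big],$$
so that $|\mathcal E|\le CN$. Let $\mathrm{KL}$ denote relative entropy. Along the evolution,
$$\frac d{dt}\mathcal E(\pi_t)=-\sum_x\mathrm{KL}(\pi_t\,|\,\pi_t^{x,x+1})+N^{-\theta}\big(\Psi(\pi_t)+\Psi'(\pi_t)\big)+O(1/N).$$
Here $\Psi'$ is the right-boundary analogue of
$$\Psi(\pi)=\sum_{\xi,\xi',\zeta}\pi(\xi,\zeta)\,\mathsf r(\xi,\xi')\Big[\log\frac{\pi(\xi',\zeta)}{\pi(\xi,\zeta)}-\lambda_0(|\xi'|-|\xi|)\Big],$$
where $\zeta$ ranges over configurations outside $W$. The functional $\Psi$ is concave, upper semicontinuous and bounded above. By the log-sum inequality, it does not decrease when coordinates outside $W$ are summed out.

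Fix $a>0$ and any sequence of initial states. Let $\bar\pi$ be the average of $\pi_t$ over $[0,aN^2]$. By convexity,
$$0\le\sum_x\mathrm{KL}(\bar\pi\,|\,\bar\pi^{x,x+1})\le N^{-\theta}\big(\Psi(\bar\pi)+\Psi'(\bar\pi)\big)+C_a/N .$$
Since $\theta>0$, every subsequential limit of $\bar\pi$ seen from the left end is exchangeable. By de Finetti's theorem it is a mixture $\int\nu_\rho\,m(d\rho)$. Since $\theta<1$, we also have $\liminf(\Psi+\Psi')(\bar\pi)\ge0$.

Bound $\Psi(\bar\pi)$ by its value on the marginal on $W\cup[1,n]$. Let $N\to\infty$ along the subsequence, and then let $n\to\infty$. Under the mixture, the conditional law of the window given the sites $1,\dots,n$ converges almost surely to $\nu_\rho$. Semicontinuity and Fatou's lemma give
$$\limsup\Psi(\bar\pi)\le\int\Psi(\nu_\rho)\,m(d\rho)=\int\mathcal J(\rho)\,(\operatorname{logit}\rho-\operatorname{logit}\alpha)\,m(d\rho).$$
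Irreducibility gives $\mathcal J(0)>0>\mathcal J(1)$. So the integrand is strictly negative for $\rho\ne\alpha$, and equals $-\infty$ at $0$ and $1$. The same holds at the right end. Hence $m=\delta_\alpha$, and
$$\sup_\eta\Big|\frac1{aN^2}E_\eta\int_0^{aN^2}(\eta_s(0)-\alpha)\,ds\Big|\longrightarrow0 .$$

Identity (7.3) remains valid for slow boundaries. Apply it to a sine mode, and divide by $N$. Cut the boundary term into blocks of length $aN^2$, and freeze the exponential weight on each block. The conditional means of the block averages are $o(1)$, and the centred blocks are orthogonal. So this term has $L^2$ norm $O(\sqrt a)+o(1)$, uniformly in $t$. The martingale term is $O(N^{-1/2})$.

Since $a$ is arbitrary, $\sup_tN^{-1}\|\langle G,\eta_t-\rho^N_t\rangle\|_2\to0$. Both laws of large numbers follow as in Section 7.2. ∎
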